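\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper,left=2cm,top=3cm,right=2cm,bottom=2cm]{geometry}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\theoremstyle{plain}
\newtheorem{proposition}[example]{Proposition}
\newtheorem{theorem}[example]{Theorem}
\newtheorem{lemma}[example]{Lemma}
\newtheorem{corollary}[example]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\f}{\mathcal{F}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\odd}{\mathrm{odd}}

\begin{document}

\title{The Hopf conjecture for Killing foliations of defect at least three}
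\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Killing foliation of a compact manifold, with even codimension and positive transverse curvature, has positive basic Euler characteristic whenever its structural algebra has dimension at least three. Earlier results needed this dimension to grow linearly with the codimension. Infinitesimally polar singular Killing foliations are included. The proof goes through a theorem on orbifolds which also improves the known result for manifolds: Hopf's conjecture on the Euler characteristic holds in the presence of an isometric $T^3$-action. In the equivariantly formal, transversely orientable case we show that a structural algebra of dimension at least five forces the basic cohomology to be that of a sphere or of a complex or quaternionic projective space. The number five is optimal.
\end{abstract}

\maketitle
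\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By Molino's theory \cite{molino}, the leaf closures of a Killing foliation $\f$ are the orbits of a transverse action of an Abelian Lie algebra $\fa$, its structural algebra. The dimension of $\fa$ is called the \emph{defect} of $\f$. Equivariant basic cohomology, introduced by Goertsches and T\"oben \cite{GT} and extended to singular foliations by Caramello \cite{caramello}, allows one to study this action as if it were that of a torus. One of its main consequences is that the basic Euler characteristic $\chi(\f)$ can be computed on the union $M^\fa$ of the closed leaves (\cite[Theorem D]{caramello}, after \cite{CT1} in the regular case). Localization does not, however, say what the topology of $M^\fa/\f$ is.

That question is most pressing in positive curvature. Hopf conjectured that a compact, even-dimensional, positively curved manifold has positive Euler characteristic. For a positively curved Killing foliation of even codimension $q$, Caramello and T\"oben \cite{CT1} proved that $\chi(\f)>0$ if the defect is at least $q/4-1$, adapting a theorem of P\"uttmann and Searle \cite{PS}. Caramello and dos Santos \cite{CS} recently obtained the same bound for infinitesimally polar singular foliations. We replace it by a constant. Here \emph{positively curved} means that the transverse sectional curvature has a positive lower bound on the regular locus.

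\begin{thmx}\label{thmA}
Let $\f$ be a positively curved Killing foliation of even codimension on a compact connected manifold $M$, either regular or singular and infinitesimally polar. If $\dim\fa\geq3$, then $M^\fa/\f$ is non-empty and has no real cohomology in odd degrees, and $\chi(\f)>0$.
\end{thmx}

This is proved in Section \ref{sec:fol}. Known deformation and resolution theorems reduce it to torus actions on orbifolds, for which we prove the following.

\begin{thmx}\label{thmB}
Let a torus $T$ of dimension at least $3$ act effectively and isometrically on a compact, connected, positively curved orbifold $\oo$.
\begin{enumerate}[(i)]
\item If $\oo$ is orientable, every component of $\oo^T$ has the real cohomology algebra of a point, a sphere, $\CP^m$, $\HP^m$, $\Sp^2\times\HP^m$ or $\Sp^3\times\HP^m$.
\item If $\dim\oo$ is even, then $\chi(\oo)>0$.
\end{enumerate}
\end{thmx}

The two parts are Theorem \ref{thm:fixed} and Corollary \ref{cor:hopf}. To our knowledge they are new even for manifolds. In that case Kennard \cite{kennard} proved Hopf's conjecture for tori of logarithmic rank in dimensions divisible by four, Kennard, Wiemeler and Wilking \cite{KWW} proved it for $T^5$, and Nienhaus \cite{nienhaus} proved it for $T^4$.

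From these works we take the strategy of finding two fixed point sets that meet transversely and applying Wilking's connectedness lemma \cite{wilking}. They continue with periodicity theorems based on Steenrod operations. These need Poincar\'e duality with finite coefficients, which orbifolds lack, and they need the codimensions to be small. We use instead the equivariant first Pontryagin class of the normal bundle of one of the two sets. Frankel's theorem shows that this class is nilpotent at exactly one fixed component, and the localization formula then forces it to induce four-periodicity there, whatever the codimensions. Our treatment of $H^3$ plays the role of the $b_3$ lemma of \cite{KWW}. The transverse pair comes from the Sylvester--Gallai theorem, whose use in transformation groups goes back at least to Skjelbred \cite{skjelbred}.

In the equivariantly formal case we can determine the whole cohomology.

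\begin{thmx}\label{thmC}
Let a torus of dimension at least $5$ act effectively and isometrically on a compact, connected, orientable, positively curved orbifold $\oo$ with $H^{\odd}(\oo;\RR)=0$. Then $\oo$ has the real cohomology algebra of a sphere, $\CP^m$ or $\HP^m$.
\end{thmx}

\begin{thmx}\label{thmD}
Let $\f$ be a regular, transversely orientable, positively curved Killing foliation of even codimension on a compact connected manifold. If $\f$ is equivariantly formal and $\dim\fa\geq5$, then $H(\f)$ is isomorphic to the real cohomology algebra of a sphere, $\CP^m$ or $\HP^m$.
\end{thmx}

Theorem \ref{thmC} is proved in Section \ref{sec:formal} and Theorem \ref{thmD} in Section \ref{sec:fol}. Both fail in rank four (Example \ref{ex:sharp}). For manifolds, the conclusion of Theorem \ref{thmC} was obtained in \cite{KWW} for $T^7$, and the fixed point theorem of \cite{nienhaus} saves one dimension in that approach. Goertsches and Wiemeler \cite{GW} treated GKM actions with three-independent weights. We follow these papers in reconstructing the cohomology from the fixed sets of subtori of codimension two.

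We do not treat singular foliations that fail to be infinitesimally polar, that is, those whose transverse curvature is locally unbounded \cite{LT}. In particular, the strong Molino conjecture discussed in \cite{caramello} is neither used nor settled here.

\section{Torus actions on positively curved orbifolds}

\subsection{Preliminaries}

Cohomology has real coefficients. Unless otherwise stated, $\oo$ is a compact, connected, oriented, positively curved orbifold, and $T$ is a $d$-dimensional torus acting on it effectively and isometrically. We write $\ft$ for the Lie algebra of $T$ and $R=\mathrm{S}(\ft^*)$, with linear forms in degree $2$.

For $\fk\subset\ft$, let $\oo^\fk$ be the common zero set of the corresponding Killing fields. We call its components \emph{faces}. In a chart, a face is a totally geodesic submanifold invariant under the local group, so it is a possibly non-effective suborbifold. A generic element of $\fk$ orients its normal bundle. Hence every face $P$ is oriented, has even codimension and satisfies Poincar\'e duality. By Bochner's theorem, $H^1(P)=0$ unless $\dim P=1$.

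The \emph{rank} of $P$ is the codimension in $\ft$ of the subalgebra vanishing on $P$. If $p\in P^T$, it is the dimension of the span of the weights of $P$ at $p$. For a subspace $W\subset\ft^*$, a \emph{$W$-face} is a component of $\oo^{W^\perp}$. An \emph{edge} is a face of rank one; its weights are multiples of a single linear form, which we call its weight. For $u\in H_T(P)$ and $p\in P^T$, we denote by $u(p)\in R$ the restriction of $u$ to $p$.

We use the following standard facts about a face $P$ (see \cite{AP}, and \cite{meinrenken} for (F3) on orbifolds). The first three also apply to subtori.
\begin{enumerate}[(F1)]
\item If $\fp\subset R$ is a prime ideal and $\fk=(\fp\cap\ft^*)^\perp$, then restriction is an isomorphism $H_T(P)_\fp\cong H_T(P^\fk)_\fp$.
\item $\chi(P^\fk)=\chi(P)$ and $\dim H^{\odd}(P^\fk)\leq\dim H^{\odd}(P)$, with equality if the action is equivariantly formal.
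\item $\int_Pu=\sum_Cc_C\int_Cu/e(\nu_C)$, where $C$ runs over the components of $P^T$ and $c_C>0$. The left side is a polynomial, and vanishes if $\deg u<\dim P$. Modulo nilpotents, $e(\nu_C)$ is a non-zero multiple of the product of the weights at $C$.
\item If $H^{\odd}(P)=0$, then $H_T(P)$ is a free $R$-module, it embeds in $H_T(P^T)$, and it is generated as an $R$-algebra by lifts of generators of $H(P)$. Evaluating polynomials at $\xi\in\ft$ gives an isomorphism of ungraded algebras $H_T(P)\otimes_R\RR\cong H(P^\xi)$.
\end{enumerate}

We also need two theorems on finite subsets of a real projective space. By the \emph{Sylvester--Gallai theorem}, if such a set is not collinear, some line contains exactly two of its points. The \emph{Edelstein--Kelly theorem} \cite{EK} concerns three disjoint, non-empty finite sets such that every line meeting two of them meets the third. It says that they lie in a projective subspace of dimension at most $3$.

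\subsection{The connectedness lemma}

The theorems of Frankel \cite{frankel} and Wilking \cite{wilking} carry over to orbifolds with their original proofs, as we now check.

\begin{lemma}\label{lem:conn}
Let $N_1,N_2$ be faces contained in an $n$-dimensional face $P$, with codimensions $k_1\leq k_2$ in $P$.
\begin{enumerate}[(a)]
\item If $k_1+k_2\leq n$, then $N_1\cap N_2\neq\emptyset$.
\item $H^i(P,N_1)=0$ for $i\leq n-2k_1+1$.
\item $H^i(N_2,N_1\cap N_2)=0$ for $i\leq n-k_1-k_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\hat P,\hat N_1,\hat N_2$ be the preimages of $P,N_1,N_2$ in the oriented orthonormal frame bundle of $\oo$. They are compact connected manifolds on which $G=\mathrm{SO}(\dim\oo)$ acts with finite stabilizers, and $\hat P\to P$ is a Riemannian submersion. Consider the energy on the space $\Omega$ of paths in $\hat P$ from $\hat N_1$ to $\hat N_2$. The constant paths form the clean intersection $\hat N_1\cap\hat N_2$.

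Every other critical point is a horizontal geodesic. Along its projection to $P$, the parallel normal fields that start tangent to $N_1$ and end tangent to $N_2$ form a space of dimension at least $(n-k_1)+(n-k_2)-(n-1)$. The second variation is negative definite on this space. Variations lift horizontally with the same energy, so the critical point has index at least $n-k_1-k_2+1$. Applied to a shortest path, this gives (a). By Morse theory it also shows that $\hat N_1\cap\hat N_2\to\Omega$ is $(n-k_1-k_2)$-connected.

Taking $N_2=N_1$, for which $\pi_i(\Omega,\hat N_1)=\pi_{i+1}(\hat P,\hat N_1)$, we find that $\hat N_1\to\hat P$ is $(n-2k_1+1)$-connected. In general the endpoint map $\Omega\to\hat N_2$ has the same homotopy fiber as $\hat N_1\to\hat P$. Hence $\hat N_1\cap\hat N_2\to\hat N_2$ is $(n-k_1-k_2)$-connected. These bounds pass to the Borel constructions for $G$, whose real cohomology is that of the quotients.
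\end{proof}

\section{Fixed components in rank three}

In this section $\fk\subset\ft$ is the Lie algebra of a subtorus of dimension at least $3$, and $F$ is a component of $\oo^\fk$, of dimension $f$. For $X\in\fk$ we write $H_X$ for equivariant cohomology with respect to $\RR X$. It is an algebra over $\RR[t]$.

\subsection{A Pontryagin class that singles out $F$}

\begin{proposition}\label{prop:pair}
If $f\geq1$, there are a face $N\supsetneq F$, an element $X\in\fk$ and a class $z\in H^4_T(N)$ with the following properties.
\begin{enumerate}[(1)]
\item $N$ is a component of the zero set of a hyperplane of $\fk$, and $N^X=N^\fk$.
\item $H^i(N,F)=0$ for $i\leq f$.
\item The image of $z$ in $H_X(N)$ restricts on $F$ to a class $z_0\in H^4(F)$ not involving $t$. On every other component of $N^X$ it restricts to a quadratic polynomial in $t$ whose leading coefficient is a non-zero real number.
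\end{enumerate}
\end{proposition}

\begin{proof}
The weights of $\fk$ on the normal bundle of $F$ span $\fk^*$, because the action is effective. By the Sylvester--Gallai theorem there are independent weights $\alpha,\beta$ such that every weight in their span is a multiple of $\alpha$ or of $\beta$. Let $N$, $N'$ and $P$ be the components containing $F$ of the zero sets of $\ker\alpha$, $\ker\beta$ and $\ker\alpha\cap\ker\beta$. Then $N$ and $N'$ meet transversely in $P$ along $F$. Exchanging $\alpha$ and $\beta$ if necessary, we may assume that $\dim N\leq\dim N'$.

By Lemma \ref{lem:conn}(c), $H^i(N,N\cap N')=0$ for $i\leq f$. As $f\geq1$, the intersection is connected, so it equals $F$. This proves (2). Choose a rational $X\in\ker\beta$ with $\alpha(X)\neq0$. Then (1) holds, and $N'$ is a component of $P^X$.

Let $\nu$ be the normal bundle of $N$ in $P$, and let $z$ be its $T$-equivariant first Pontryagin class. Along $F$ the bundle $\nu$ is tangent to $N'$, so $X$ acts trivially on it. This gives the first assertion of (3).

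On another component $C$ of $N^X$, the coefficient of $t^2$ in $z$ is a non-zero multiple of the sum of the squares of the weights of $X$ on $\nu|_C$. Suppose that these weights all vanish. Then the component $Z$ of $P^X$ containing $C$ satisfies
$$\dim Z\geq\dim P-\dim N\geq\dim P-\dim N'.$$
By Lemma \ref{lem:conn}(a), $Z$ meets $N'$. Both are components of $P^X$, so $Z=N'$. Hence $C\subset N\cap N'=F$, a contradiction.
\end{proof}

\subsection{Four-periodicity}

\begin{theorem}\label{thm:fixed}
The algebra $H(F)$ is the cohomology of a point, a sphere, $\CP^m$, $\HP^m$, $\Sp^2\times\HP^m$ or $\Sp^3\times\HP^m$. If it is not that of a point or a sphere, then the class $z_0$ of Proposition \ref{prop:pair} spans $H^4(F)$.
\end{theorem}

\begin{proof}
Assume that $H^j(F)\neq0$ for some $0<j<f$. Then $f\geq4$, since $H^1(F)=H^{f-1}(F)=0$. Take $N,X,z$ as in Proposition \ref{prop:pair}, and put $F'=N^X\setminus F$. By (2), the group $H^i_X(N,F)$ vanishes for $i\leq f$. Thus
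\begin{equation}\label{eq:inj}
H^i_X(N)\longrightarrow H^i_X(F)\quad\text{is bijective for $i<f$ and injective for $i=f$.}
\end{equation}
For $a\in H^j(F)$ with $j<f$, let $\tilde a\in H^j_X(N)$ be the class that restricts to $a\in H(F)\subset H(F)[t]$. We claim that
\begin{equation}\label{eq:seen}
a\neq0\quad\Longrightarrow\quad\tilde a|_{F'}\neq0.
\end{equation}
For $j>0$, choose $b\in H^{f-j}(F)$ with $ab\neq0$. Since $f<\dim N$, we have $\int_N\tilde a\tilde b=0$. The contribution of $F$ to (F3) is non-zero, so $F'$ must contribute too. This proves the claim for $j>0$. It also shows that $F'\neq\emptyset$, which settles the case $j=0$.

Let $0\leq j\leq f-4$ and suppose that $a\in H^j(F)$ satisfies $z_0a=0$. Then $z\tilde a=0$ by \eqref{eq:inj}. By (3), $z$ is not a zero divisor on $F'$, so $a=0$ by \eqref{eq:seen}. Multiplication by $z_0$ is therefore injective on $H^j(F)$. In terms of Betti numbers,
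$$b_j\leq b_{j+4}=b_{f-j-4}\leq b_{f-j}=b_j.$$
Hence $z_0\colon H^j(F)\to H^{j+4}(F)$ is an isomorphism for $0\leq j\leq f-4$. We now distinguish four cases, using $b_1=0$ throughout.

\emph{Case $f\equiv1\pmod4$.} Here $b_1=b_f=1$, which is impossible.

\emph{Case $f\equiv3\pmod4$.} Here $b_3=b_f=1$ and $b_2=b_{f-2}=b_1=0$. We get $\Sp^3\times\HP^m$.

\emph{Case $f\equiv0\pmod4$.} Here $b_3=b_{f-3}=b_1=0$. Given $0\neq y\in H^2(F)$, duality and periodicity provide $y'\in H^2(F)$ with $yy'=z_0$. Then $\tilde y\tilde y'=z$ by \eqref{eq:inj}, so $\tilde y(p)\neq0$ at a fixed $p\in F'$. It follows that $b_2\leq1$. It also follows that $\tilde y^2\neq0$, so $y^2\neq0$. We get $\HP^m$ or $\CP^{2m}$.

\emph{Case $f\equiv2\pmod4$.} Here $f\geq6$ and $b_2=b_f=1$. Let $y$ span $H^2(F)$, and suppose that $0\neq a\in H^3(F)$. Duality and periodicity provide $a'\in H^3(F)$ with $aa'=yz_0$, and then $\tilde a\tilde a'=\tilde yz$ by \eqref{eq:inj}. Every component $C$ of $F'$ has even dimension, so $H^1(C)=0$. Thus $\tilde a|_C$ and $\tilde a'|_C$ do not involve $t$, and neither does $(\tilde yz)|_C$. By (3), this forces $\tilde y|_C=0$ for every $C$, contradicting \eqref{eq:seen}. Hence $b_3=0$. We get $\CP^{2m+1}$ if $y^2\neq0$, and $\Sp^2\times\HP^m$ if $y^2=0$.
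\end{proof}

\begin{corollary}\label{cor:hopf}
Let $d\geq3$ and let $\oo$ be even-dimensional, but not necessarily orientable. Then $\oo^T\neq\emptyset$, $H^{\odd}(\oo^T)=0$ and $\chi(\oo)>0$.
\end{corollary}

\begin{proof}
A Killing field on $\oo$ has a zero, by Berger's argument \cite{berger}, which takes place in a chart around a minimum of its length. Applying this to a generic element of $\ft$ gives $\oo^T\neq\emptyset$. If $\oo$ is orientable, the components of $\oo^T$ have even dimension, so $H^{\odd}(\oo^T)=0$ by Theorem \ref{thm:fixed}. Otherwise, lift the action of a finite cover of $T$ to the orientation cover. Then $H(\oo^T)$ is the invariant part of the cohomology of the fixed set upstairs, and again has no odd part. Finally, $\chi(\oo)=\chi(\oo^T)>0$.
\end{proof}

\section{Orbifolds without odd cohomology}\label{sec:formal}

Throughout this section $H^{\odd}(\oo)=0$ and $d\geq5$. By (F2), every face has no odd cohomology and contains a fixed point. We call a face $P$ \emph{monogenic} if $H(P)\cong\RR[x]/(x^r)$ for some $r\geq1$, and \emph{of product type} if $H(P)\cong H(\Sp^2\times\HP^m)$ for some $m\geq0$. Theorem \ref{thm:fixed} applies to every face of rank at most two. Such a face is therefore of product type, or has the cohomology of a point, a sphere, $\CP^m$ or $\HP^m$. By (F4), a face contained in a monogenic face is monogenic.

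We will repeatedly use the following observation.
\begin{enumerate}
\item[(F5)] Suppose that $H_T(P)$ is generated by homogeneous classes $y$ and $z$, where $y$ may be zero. If $p,p'$ lie in different components of $P^T$ and $y(p)=y(p')$, then $z(p)\neq z(p')$, and $p,p'$ lie on a common edge of $P$.
\end{enumerate}
Indeed, the first assertion follows from (F4). For the second, let $\fp$ be generated by an irreducible factor of $z(p)-z(p')$. The evaluations at $p$ and $p'$ agree modulo $\fp$, so no idempotent of $H_T(P)_\fp$ separates the two points, and (F1) applies.

\subsection{Faces of rank two}

Our first goal is to rule out $\Sp^2\times\HP^m$ for $m\geq1$.

\begin{lemma}\label{lem:y}
Let $P$ be a face of rank at most two and $p\in P^T$. Let $y\in H^2_T(P)$ satisfy $y(p)=0$, and suppose that its image in $H(P)$ is non-zero and has square zero. Then $P$ is of product type and $y(y-a)=0$ for some $a\in\ft^*$. The image of $y$ in $H^2(S)$ is non-zero for every component $S$ of $P^{\ker a}$. If $a\neq0$, the subsets $\{y=0\}$ and $\{y=a\}$ of $P^T$ both have Euler characteristic $\chi(P)/2$.
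\end{lemma}

\begin{proof}
The first assertion follows from Theorem \ref{thm:fixed}. By (F4), $y^2\in R+Ry$, and evaluating at $p$ gives $y(y-a)=0$. Moreover, $H_T(P)$ is a free module over $R[y]/(y(y-a))$. Specializing at a generic element of $\ker a$ shows that each $H(S)$ is free over $\RR[y]/(y^2)$. Specializing at a generic element of $\ft$ gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:squares}
Let $Q$ be a face of rank two and $p\in Q^T$. No class $z\in H^4_T(Q)$ has both of the following properties.
\begin{enumerate}[(i)]
\item If $p',p''$ are fixed points on an edge of $Q$ with weight $\ell$, then $z(p')-z(p'')\in\RR\ell^2$.
\item Every edge of $Q$ through $p$ contains a fixed point $p'$ with $z(p')\neq z(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $z$ has both, and call the points $p'$ in (ii) \emph{neighbors}. There are at least two edges through $p$. At neighbors on different edges the values of $z$ differ by a quadratic form of rank two. By (i), such neighbors do not lie on a common edge.

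By (F5), $Q$ is not monogenic, so $H(Q)\cong H(\Sp^2\times\HP^m)$ with $m\geq1$. Take $y$ and $a$ as in Lemma \ref{lem:y}. By (F5) again, $y$ takes different values at neighbors on different edges. Hence $a\neq0$, and there are exactly two edges through $p$. One of them, $S$, has weight $a$, and $y=a$ at all its neighbors. On the other, $E$, the class $y$ vanishes at all fixed points, since its values there differ by multiples of the weight. Then $y-a$ is not a zero divisor on $E^T$, so $y|_E=0$.

Since $z$ is not constant on $E^T$, we have $z\notin R+Ry$, so $y$ and $z$ generate $H_T(Q)$. It follows that $E$ is monogenic. It also follows that the component $F_p$ of $p$ is the only component of $S^T$ on which $y=0$. By (F5), all other components of $Q^T$ on which $y=0$ lie in $E$. Lemma \ref{lem:y} now gives
$$\chi(E)=m+1,\qquad H(S)\cong H(\Sp^2\times\HP^l),\qquad\chi(F_p)=l+1,$$
for some $l<m$. Counting weights at $p$, we get $\dim E-\dim F_p=\dim Q-\dim S=4(m-l)$.

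If $H^2(E)\neq0$, then $\dim E=2m$, while $\dim F_p\geq2l$ because $F_p$ is monogenic. This is incompatible with the last equality. So $H^2(E)=0$ and $\dim E\geq4m$, which means that $E$ has codimension $2$ in $Q$. Lemma \ref{lem:conn}(b) then gives $H^2(E)\cong H^2(Q)\neq0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:ranktwo}
Every face of rank at most two is monogenic.
\end{proposition}

\begin{proof}
Such a face lies in one of rank exactly two. So it is enough to exclude a face $F$ of rank two with $H(F)\cong H(\Sp^2\times\HP^m)$ and $m\geq1$. Fix $p\in F^T$, take $y$ and $a$ as in Lemma \ref{lem:y}, and put $\ft'=\ker a$.

Apply Proposition \ref{prop:pair} to the subalgebra $\fk\subset\ft'$ that vanishes on $F$. We obtain a face $N\supset F$ of rank three, together with $X\in\fk$ and $z\in H^4_T(N)$. By Theorem \ref{thm:fixed}, $y$ and $z$ generate $H_T(F)$. The analog of \eqref{eq:inj} for $T$ shows that $y$ extends to $N$, still with $y(y-a)=0$.

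Call a face $\Pi\subset N$ of rank at most two \emph{special} if $y$ has non-zero image in $H^2(\Pi)$. Thus $F$ is special, and so is any face of $N$ of rank at most two that contains a special one. By Lemma \ref{lem:y}, a special face is of product type, $a$ lies in the span of its weights, and the components of its $\ft'$-fixed set are special. Let $\Pi$ be a special face on which $\ft'$ acts with rank one, and let $\ell\notin\RR a$ be one of its weights. We record three facts.
\begin{enumerate}[(a)]
\item \emph{$\Pi^{\ft'}$ is disconnected.} Otherwise it would be of product type with the same Euler characteristic as $\Pi$, and so would have the same dimension.
\item \emph{For $p',p''\in\Pi^T$ we have $z(p')-z(p'')\in\RR\ell^2$ modulo $a$.} Indeed, $H_T(\Pi)$ is generated by $y$ and a class of degree $4$ whose values are polynomials in $a$ and $\ell$. The values of $y$ vanish modulo $a$.
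\item \emph{If $p\in\Pi$, then $y$ and $z$ generate $H_T(\Pi)$.} By (a), there is $p'\in\Pi^T$ outside the component of $N^{\ft'}$ through $p$. If $p'\in F$, then $z(p')\not\equiv z(p)$ modulo $a$, by (F4) for $F$. If $p'\notin F$ the same holds, since $z(p')(X)\neq0=z(p)(X)$ and $a(X)=0$. Hence $z|_\Pi\notin R+Ry$.
\end{enumerate}

If $a=0$, all edges of $F$ are special. By (a), (b) and (F5), the class $z$ then contradicts Lemma \ref{lem:squares} for $Q=F$.

Suppose that $a\neq0$. Choose two weights of $N$ at $p$ that are independent modulo $a$, let $W$ be their span, and let $Q$ be the $W$-face through $p$. Since $a\notin W$, we may write $H_T(Q)$ as a polynomial ring in $a$, using a complement of $\RR a$ that contains $W$. We show that the constant term of $z|_Q$ contradicts Lemma \ref{lem:squares}. This amounts to checking (i) and (ii) for $z$ modulo $a$.

For an edge $E\subset Q$ with weight $\ell$, let $\Pi_E$ be the $\operatorname{span}(a,\ell)$-face containing it. If one fixed point of $E$ lies in a special component of $N^{\ft'}$, then $\Pi_E$ is special, and so all fixed points of $E$ do. The point $p$ has this property. The union of the edges of $Q$ is connected, by the Chang--Skjelbred lemma \cite{CSk}. Hence every $\Pi_E$ is special, and (i) follows from (b).

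For (ii), let $p\in E$ and suppose that $z(p')\equiv z(p)$ modulo $a$ for all $p'\in E^T$. Let $S$ be the component of $\Pi_E^{\ft'}$ through $p$. By (c) and (F4), $E^T\subset S$ and $H_T(\Pi_E)\to H_T(S)$ is onto. The face $S$ is an edge with weight $a$. By (F1), some $u\in H_T(\Pi_E)$ therefore restricts to $a^k$ times a top class on the component of $S^T$ through $p$, for some $k$, and to zero on the other components. Now (F3) gives $\int_Eu=ca^k\ell^{-j}$ with $c\neq0$ and $j\geq1$. This is not a polynomial, a contradiction.
\end{proof}

\subsection{From rank two to the whole orbifold}

Let $F_1,\dots,F_s$ be the components of $\oo^T$, and write $H(F_i)=\RR[h_i]/(h_i^{n_i})$. Let $I$ be a set consisting of $n_i$ copies of each index $i$, so that $r:=|I|=\chi(\oo)$. If $J\subset I$ contains $m_i$ copies of $i$, let $H_J$ be the image of $H_T(\oo)$ in $\bigoplus_iR[h_i]/(h_i^{m_i})$.

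If $u\notin J$ is a copy of $i$, the kernel of $H_{J\cup\{u\}}\to H_J$ is $\mathfrak b(J,u)\,h_i^{m_i}$ for a homogeneous ideal $\mathfrak b(J,u)\subset R$. For $u\neq v$, let $\delta_{uv}$ be a greatest common divisor of the elements of $\mathfrak b(\{v\},u)$. Put $D_{uv}=\deg\delta_{uv}+\deg h_i$ if $u$ and $v$ are both copies of $i$, and $D_{uv}=\deg\delta_{uv}$ otherwise.

Let $\fp\subset R$ be a prime such that all $(\fp\cap\ft^*)$-faces $P$ are monogenic. By (F1), $H_T(\oo)_\fp=\bigoplus_PH_T(P)_\fp$. If $x$ generates $H_T(P)$ and $F_i\subset P$, write $x|_{F_i}=x_i+g_ih_i+\cdots$ with $x_i,g_i\in R$. The $x_i$ are distinct, and $g_i\neq0$ when $n_i\geq2$. So the image of $H_T(P)$ in the truncation given by $J$ is $R[x]/\prod_{F_j\subset P}(x-x_j)^{m_j}$. It follows that, for copies $u$ of $i$ and $v$ of $j$, and up to units of $R_\fp$,
\begin{equation}\label{eq:delta}
\delta_{uv}=\begin{cases}x_i-x_j&\text{if $i\neq j$ and $F_i,F_j$ lie in the same $P$,}\\ g_i&\text{if $i=j$,}\\ 1&\text{otherwise,}\end{cases}
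\qquad\quad
\mathfrak b(J,u)_\fp=\Big(\prod_{w\in J}\delta_{uw}\Big).
\end{equation}
By Proposition \ref{prop:ranktwo} this applies to all primes of height one. In particular $\delta_{uv}$ is a product of weights, and $D_{uv}=D_{vu}$.

\begin{proposition}\label{prop:mono}
The orbifold $\oo$ is monogenic, and every $D_{uv}$ equals the degree of its generator.
\end{proposition}

\begin{proof}
Let $Y\subset\operatorname{Spec}R$ be the set of primes that do not contain three independent weights. By Proposition \ref{prop:ranktwo}, \eqref{eq:delta} holds at every point of $Y$. Thus the kernel of $H_{J\cup\{u\}}\to H_J$ defines a trivial line bundle on $Y$. The complement of $Y$ has codimension at least three, so the structure sheaf of $Y$ has $H^0=R$ and $H^1=0$.

By induction on $|J|$, the modules $\Gamma(Y,H_J)$ are free and the maps between them are onto. As $H_T(\oo)$ is free, it equals $\Gamma(Y,H_I)$, and hence $H_J=\Gamma(Y,H_J)$ for all $J$. We conclude that $\mathfrak b(J,u)$ is generated by $\prod_{w\in J}\delta_{uw}$. Moreover, for \emph{any} ordering $u_0,u_1,\dots$ of $J$, the module $H_J$ has a basis with degrees $\sum_{l<k}D_{u_lu_k}$, for $k=0,1,\dots,|J|-1$.

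Take $|J|=3$, and let $A\leq B\leq C$ be the three numbers $D_{uv}$. The unordered pairs $\{A,B+C\}$ and $\{C,A+B\}$ coincide, so $A=B=C$ or $A=B=0$. Therefore ``$u=v$ or $D_{uv}>0$'' is an equivalence relation, and $D_{uv}$ is constant on each class. There is only one class, since $H^0_T(\oo)=\RR$. Hence all $D_{uv}$ equal some $D>0$, and $H_T(\oo)$ has a basis with degrees $0,D,\dots,(r-1)D$.

Let $x$ be the basis element of degree $D$. For degree reasons, $1$ and $x$ span each $H_{\{u,v\}}$. So the values $x_i-x_j$ and $g_i$ of this $x$ are non-zero real multiples of the corresponding $\delta_{uv}$. It follows that $\prod_j(x-x_j)^{m_j}$ generates the kernel of $H_{J\cup\{u\}}\to H_J$. Hence $x$ generates $H_T(\oo)$.
\end{proof}

\subsection{The degree of the generator}

If $r=2$, then $\oo$ has the cohomology of a sphere. The next proposition therefore completes the proof of Theorem \ref{thmC}.

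\begin{proposition}
If $r\geq3$, the generator of $H(\oo)$ has degree $2$ or $4$.
\end{proposition}

\begin{proof}
Let the degree be $2e$, and suppose that $e\geq3$. For a subspace $W\subset\ft^*$, let $c_{uv}(W)$ be the number of linear factors of $\delta_{uv}$ that lie in $W$, increased by $\frac12\deg h_i$ if $u$ and $v$ are both copies of $i$. All faces are now monogenic, so \eqref{eq:delta} holds for the prime generated by $W$. It shows that $c_{uv}(W)>0$ exactly when the components of $u$ and $v$ lie in the same $W$-face, and that the generator of this face then has degree $2c_{uv}(W)$. Consequently, for distinct $u,v,w\in I$:
\begin{enumerate}[(P1)]
\item The numbers $c_{uv}(W)$, $c_{uw}(W)$, $c_{vw}(W)$ are equal, or at least two of them vanish.
\item If $\dim W\leq2$ and all three are positive, they are at most $2$.
\end{enumerate}
Here (P2) follows from Theorem \ref{thm:fixed}, as the face has Euler characteristic at least $3$. If $s=1$, then (P2) is violated by a subspace spanned by at most two factors of $\delta_{uv}$. So $s\geq2$.

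For $i\neq j$, let $\Delta_{ij}$ be the multiset of the $e$ factors of the corresponding $\delta_{uv}$, regarded as points of $\mathbb P(\ft^*)$. Let $W_{ij}\subset\ft^*$ be its span. The $W_{ij}$ together span $\ft^*$. Indeed, for their sum $W$ there is a $W$-face with the same Euler characteristic and the same generator degree as $\oo$, and this face must be $\oo$.

\emph{Step 1: for distinct $i,j,k$, one of $W_{ij},W_{ik},W_{jk}$ contains the other two.} Suppose not. By (P1), each of the three is a hyperplane of their sum and contains no point of the other two multisets. A line through $\ell\in\Delta_{ij}$ and $\ell'\in\Delta_{ik}$ thus contains exactly one point $\ell''\in\Delta_{jk}$, and the three points have the same multiplicity $\mu$. The differences $x_i-x_j$, $x_i-x_k$, $x_j-x_k$ in the corresponding face are non-zero multiples of $\ell^\mu,\ell'^\mu,\ell''^\mu$. So these powers are linearly dependent, which forces $\mu=1$. Hence $\Delta_{ij}$ has $e\geq3$ distinct points.

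For $\ell\in\Delta_{ij}$, the projection $\pi_\ell\colon W_{ik}\to W_{jk}$ along $\ell$ maps $\Delta_{ik}$ onto $\Delta_{jk}$. The automorphisms $\pi_{\ell_1}^{-1}\pi_{\ell_2}$ of $W_{ik}$ preserve a linear functional with kernel $W_{ij}\cap W_{ik}$. They therefore permute the representatives of $\Delta_{ik}$ on which this functional equals $1$, and so generate a finite group. This group fixes the hyperplane $W_{ik}\cap W_{jk}$ pointwise, so it has order at most $2$. But the $e\geq3$ maps $\pi_\ell$ are distinct, a contradiction.

Now number the components so that $\dim W_{12}$ is maximal. By Step 1, $W_{12}$ contains every $\Delta_{1k}$, and then every $\Delta_{jk}$ by (P1). Thus $W_{12}=\ft^*$.

We will twice use the following remark. Suppose that a set $\Delta$ spans $\mathbb P(\ft^*)$ and has no three collinear points. Then some projective plane contains exactly three points of $\Delta$. To see this, project from one point of $\Delta$ and apply the Sylvester--Gallai theorem.

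\emph{Step 2: if $W_{ij}=\ft^*$, then $F_i$ is a point.} Otherwise let $u,u'$ be copies of $i$, and let $v$ be a copy of $j$. By (P1), $c_{uu'}(W)=c_{uv}(W)$ whenever $W$ meets $\Delta_{ij}$. By (P2), the points of $\Delta_{ij}$ are simple and no three are collinear. Taking $\dim W=1$, we see that $\deg h_i=2$ and that no factor of $\delta_{uu'}$ belongs to $\Delta_{ij}$.

Take a plane with exactly three points of $\Delta_{ij}$. It contains a factor $\ell'$ of $\delta_{uu'}$. The line joining $\ell'$ to any of the three points has $c_{uu'}\geq2$, so it contains exactly two of them. This divides three points into pairs, which is absurd.

\emph{Step 3: $\Delta_{1k}=\Delta_{2k}=\Delta_{12}$ for all $k\geq3$.} By (P1), a point belongs either to at most one of these multisets, or to all three with the same multiplicity. Remove the common points. If the multisets differ, three disjoint non-empty sets remain, and by (P1) every line meeting two of them meets the third. By the Edelstein--Kelly theorem they span a subspace $U\subset\ft^*$ with $\dim U\leq4$. A line joining a common point to one of the remaining sets meets the other two, again by (P1). So the common points lie in $U$ as well. This contradicts $\dim W_{12}=d\geq5$.

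By Steps 2 and 3, all $F_i$ are points and $s=r\geq3$. By (P2), the points of $\Delta_{12}$ are simple and no three are collinear. Choose a plane containing exactly three of them, $\ell_1,\ell_2,\ell_3$. For non-empty $K\subset\{1,2,3\}$, let $P_K$ be the face through $F_1$ determined by the span of the $\ell_k$ with $k\in K$. It contains all fixed points, its generator has degree $2|K|$, and its dimension is $2|K|(r-1)$. Apply Lemma \ref{lem:conn}(c) to $P_{12},P_{13}\subset P_{123}$, whose intersection is $P_1$. We get $H^i(P_{12},P_1)=0$ for $i\leq2(r-1)$, and in particular for $i\leq4$. Hence $0=H^2(P_{12})\cong H^2(P_1)\neq0$. This is the final contradiction.
\end{proof}

A simply connected, rationally elliptic manifold with positive Euler characteristic has no odd cohomology \cite{halperin}. Theorems \ref{thmB} and \ref{thmC} thus have the following consequence.

\begin{corollary}
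A compact, simply connected, rationally elliptic, even-dimensional manifold with positive curvature and an effective isometric $T^5$-action has the rational cohomology of a sphere, $\CP^m$ or $\HP^m$.
\end{corollary}

\section{Applications to Killing foliations}\label{sec:fol}

We now return to foliations. We write $H(\f)$ for basic cohomology and $H_\fa(\f)$ for equivariant basic cohomology. As in \cite{caramello}, $\f$ is \emph{equivariantly formal} if $H_\fa(\f)\cong\mathrm S(\fa^*)\otimes H(\f)$ as $\mathrm S(\fa^*)$-modules. The link with orbifolds is the following theorem of Caramello and T\"oben, which builds on work of Haefliger and Salem.

\begin{theorem}[\cite{CT1,CT2}]\label{thm:model}
Let $\f$ be a regular, positively curved Killing foliation of codimension $q$ and defect $d$ on a compact connected manifold $M$. Then $\f$ deforms, within its leaf closures, to an arbitrarily close foliation $\mathcal G$ with compact leaves. The quotient $\oo=M/\mathcal G$ is a positively curved $q$-dimensional orbifold. It carries an effective isometric action of a $d$-dimensional torus $T$, whose orbits are the images of the leaf closures of $\f$. Moreover:
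\begin{enumerate}[(i)]
\item $\chi(\f)=\chi(\oo)$, and $H_\fa(\f)\cong H_T(\oo)$ as graded $\RR$-algebras;
\item if $\f$ is equivariantly formal, so is the $T$-action, and $\dim H^j(\f)=\dim H^j(\oo)$ for all $j$.
\end{enumerate}
\end{theorem}

\subsection{Positivity of the basic Euler characteristic}

\begin{proof}[Proof of Theorem \ref{thmA}]
Suppose first that $\f$ is regular, and take $\oo$ as in Theorem \ref{thm:model}. A leaf closure has dimension $\dim\f$ exactly when its image in $\oo$ is a point. So $M^\fa/\f$ is homeomorphic to $\oo^T$, and the theorem follows from Corollary \ref{cor:hopf}.

If $\f$ is singular and infinitesimally polar, consider Lytchak's geometric resolution \cite{lytchak}. By \cite{CS}, it is a regular Killing foliation of a compact connected manifold, with the same codimension, structural algebra, basic cohomology and lower curvature bound as $\f$. It also has the same leaf space, and closed leaves correspond. The regular case applies to it.
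\end{proof}

\subsection{The equivariantly formal case}

\begin{proof}[Proof of Theorem \ref{thmD}]
The orbifold $\oo$ of Theorem \ref{thm:model} is orientable, because $\mathcal G$ is close to $\f$. Its $T$-action is equivariantly formal, so $H^{\odd}(\oo)=0$ by (F2) and Corollary \ref{cor:hopf}. By Theorem \ref{thmC}, $H(\f)$ has the Betti numbers of a sphere, $\CP^m$ or $\HP^m$. Moreover, the $\RR$-algebra $H_\fa(\f)\cong H_T(\oo)$ is generated by $d+1$ homogeneous elements. By equivariant formality, $H(\f)$ is its quotient by the ideal generated by $d$ independent elements of degree $2$. Hence $H(\f)$ is generated by one element, and the Betti numbers determine it.
\end{proof}

\begin{example}\label{ex:sharp}
Let a torus $T$ act effectively and isometrically on a compact manifold $N$, and let $\f$ be the flow on $N\times\Sp^1$ given by a dense one-parameter subgroup of $T\times\Sp^1$. This is a Killing foliation of defect $\dim T$ whose transverse metric is that of $N$. Its basic forms are the $T$-invariant forms on $N$, so $H(\f)=H(N)$ and $H_\fa(\f)=H_T(N)$. Thus Theorem \ref{thmA} contains the manifold case of Theorem \ref{thmB}(ii).

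Now take for $N$ the Cayley plane or the Wallach manifold $F_4/\mathrm{Spin}(8)$ \cite{wallach}, with the maximal torus of $F_4$. These manifolds are positively curved and have no odd cohomology. Hence the number $5$ cannot be lowered in Theorem \ref{thmC} or in Theorem \ref{thmD}.
\end{example}

\end{document}
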